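\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\prim}{\mathrm{prim}}

\title{Vanishing cycles of hyperplane sections:\\ monodromy and Hodge level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\def\thefootnote{}
\footnote{{\it Mathematics Subject Classification (2020)}. 14D05, 14C30, 14N30}}

\begin{abstract}
\noindent
The smooth varieties $X\subset\P^N$ whose hyperplane sections have finite
monodromy have been classified in dimension $n\le 3$. We prove that they are
uniruled in every dimension except possibly $5$ and $7$, and that they are
covered by lines or conics if $n$ is even or $n\ge 29$. More generally, in
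every embedding of a non-uniruled $n$-fold the vanishing cohomology has Hodge
level greater than $\sqrt{n/3+1}-2$. As a consequence we obtain a
Noether--Lefschetz theorem for arbitrary very ample bundles.
\end{abstract}

\noindent
Let $X\subset\P^N$ be a smooth connected complex projective variety of
dimension $n\ge2$, with hyperplane class $H$ and canonical class $K$. The
{\it vanishing cohomology} of a smooth hyperplane section $Y$ is the kernel of
the Gysin map,
\begin{equation}\label{defV}
V:=\ker\big(H^{n-1}(Y,\Q)\to H^{n+1}(X,\Q)\big).
\end{equation}
As $Y$ moves through the smooth hyperplane sections, $V$ is acted on by the
{\it monodromy group} $G\subset GL(V)$. The {\it level} $\ell$ of $V$ is the
largest value of $p-q$ with $V^{p,q}\ne0$, and we put $\ell=-1$ if $V=0$.

By a theorem of Deligne \cite[\S4.4]{De80}, either $G$ is finite, or it is
Zariski dense in the symplectic or orthogonal group of $V$. The first
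alternative occurs exactly when $\ell\le0$. The question is which varieties
fall under it. Our main result is the implication
\begin{equation}\label{main}
G\hbox{ finite}\quad\Longrightarrow\quad X\hbox{ uniruled}\qquad\quad(n\ne5,7).
\end{equation}
It is new for even $n\ge4$ and for odd $n\ge9$. We were not able to decide the
cases $n=5$ and $n=7$.

The proof rests on one inequality. Let $J$ be the bundle of first jets of
$\cO_X(1)$, which has rank $n+1$, and put
\begin{equation}\label{polar}
\Gamma:=c_{n-1}(J),\qquad d_0:=c_n(J),\qquad d_1:=H\cdot\Gamma .
\end{equation}
Thus $\Gamma$ is the class of the polar curve of a net of hyperplanes. The
number $d_0$ is the degree of the dual variety $X^*$ if this is a hypersurface,
and is zero otherwise. We shall show that
\begin{equation}\label{ineq}
2K\cdot\Gamma\;\le\;\big(3(\ell+1)^2-n\big)\,d_0+\big(3(\ell+2)^2-n-3\big)\,d_1 .
\end{equation}
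Polar curves sweep out $X$. So a level that is small compared with $\sqrt n$
makes $K$ negative on a covering family of curves, and this produces rational
curves. The precise statements are Theorems \ref{formula}, \ref{level} and
\ref{finite}.

\section{Introduction}

The theory of Lefschetz pencils is at its most useful when the vanishing cycles
are non-zero and the monodromy is large. For $n$ even, the non-vanishing of $V$
is in essence the Condition (A) of Katz \cite{Ka}. For $n$ odd, the
infiniteness of $G$ is what makes the Noether--Lefschetz theorem work
\cite{De73}. Both hold once $H$ is replaced by a large multiple. For a given
embedding they can fail, as the quadrics and the cubic threefold show.

The failures are understood in low dimension. Zak \cite{Za} proved that a
surface with $V=0$ is swept out by lines, or is the Veronese surface or an
isomorphic projection of it. A threefold has finite monodromy exactly when
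$H^0(K+H)=0$, and such threefolds were listed by Sommese \cite{So}. This list
was used by Lvovski \cite{Lv22} and Fedorov \cite{Fe} to find the threefolds
with the smallest groups $G$. In higher dimension, Ein's results \cite{Ein}
cover the case where $X^*$ is not a hypersurface. See also Lanteri and Struppa
\cite{LS} for varieties with the Betti numbers of their hyperplane sections,
and \cite{Lv94} for the link between finite monodromy and adjunction. In
\cite{Lv13} Lvovski gave a new proof of Zak's theorem and asked what can be
said about varieties of higher dimension that violate Condition (A).

Our starting point is that the second moment of the Hodge numbers of a
$j$-fold is a combination of the Chern numbers $c_j$ and $c_1c_{j-1}$. This is
due to Narasimhan and Ramanan \cite{NR} and to Libgober and Wood \cite{LW}. Li
and Peternell \cite{LP} recently compared this identity on a variety and on a
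divisor, in their work on compactifications of homology cells. We combine it on
four consecutive linear sections, in such a way that $c_1$ is multiplied by the
class of a moving curve.

In Section 2 we attach a Laurent polynomial to each linear section, tabulate
some examples and state the theorems. Section 3 contains the proofs. In
Section 4 we deduce large monodromy and Noether--Lefschetz theorems, and in
Section 5 we explain what is missing in dimensions $5$ and $7$.

\section{Hodge polynomials of linear sections}

Cohomology is taken with rational coefficients. For a pure Hodge structure $A$
we write
$$[A]:=\sum_{p,q}h^{p,q}(A)\,z^{p-q}.$$
This is symmetric in $z$ and $z^{-1}$ and is unchanged by Tate twists. The
degree of a Laurent polynomial means its largest exponent, so the degree of
$[A]$ is the level of $A$.

Let $X=X_n\supset X_{n-1}\supset\dots\supset X_0$ be general linear sections,
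with $\dim X_j=j$. Let $V_j\subset H^j(X_j)$ be the vanishing cohomology of
$X_j$ as a hyperplane section of $X_{j+1}$, and put $V_{-1}=0$. Thus
$V=V_{n-1}$. For $1\le j\le n$ we define
\begin{equation}\label{defPhi}
\Phi_j(z):=[H^j_\prim(X_j)]+(z+z^{-1})[V_{j-1}]+[V_{j-2}].
\end{equation}
The coefficients of $\Phi_j$ are non-negative, and all its exponents have the
parity of $j$. If $\Phi_j=\sum_k a_kz^k$, we put $\sigma_j:=\sum_k k^2a_k$.
Finally, let
$$\kappa:=2K\cdot\Gamma+n(d_0+d_1).$$

Here are some examples. We abbreviate $z^k+z^{-k}$ to $\{k\}$, and $v_2$
denotes the second Veronese embedding.
\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c|c|c}
$X$ & $\ell$ & $\Phi_n$ & $\Phi_{n-1}$ & $-K\cdot\Gamma$ & $\kappa$\\ \hline
quadric, $n$ even & $-1$ & $2$ & $\{1\}$ & $2n$ & $0$\\
$v_2(\P^n)$, $n$ even & $-1$ & $n+1$ & $\binom{n+1}2\{1\}$ & $\frac12n(n+1)^2$ & $0$\\
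cubic threefold & $0$ & $12\{1\}$ & $\{2\}+10$ & $24$ & $60$\\
type $(2,2)$, $n$ odd & $0$ & $(2n+2)\{1\}$ & $\frac{n-1}2\{2\}+3n+1$ & $4n(n-1)$ & $12n$\\
cubic surface & $1$ & $\{2\}+10$ & $3\{1\}$ & $6$ & $24$\\
quartic surface & $1$ & $4\{2\}+28$ & $6\{1\}$ & $0$ & $96$\\
cubic fourfold & $1$ & $6\{2\}+36$ & $12\{1\}$ & $72$ & $144$
\end{tabular}
\end{center}
In each row the degree increases by one from $\ell$ to $\Phi_n$ and by at most
one more from $\Phi_n$ to $\Phi_{n-1}$. One can also check that $\kappa$ is
determined by the two polynomials. Both features are general.

\begin{Thm}\label{formula}
For every smooth $X\subset\P^N$ of dimension $n\ge2$ we have:\\
{\rm 1.} $\Phi_n(1)=d_0$ and $\Phi_{n-1}(1)=d_1$.\\
{\rm 2.} $3(\sigma_n+\sigma_{n-1})=\kappa+3d_1=2K\cdot\Gamma+nd_0+(n+3)d_1$.\\
{\rm 3.} $\deg\Phi_n\le\ell+1$ and $\deg\Phi_{n-1}\le\ell+2$.
\end{Thm}
Parts 1 and 2 are established in Lemma \ref{moments}, and part 3 in Lemma
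\ref{degrees}. Part 1 is the classical formula for the class of a variety, see
\cite[Exp.~XVII]{Ka}. Parts 1 and 3 give $\sigma_n\le(\ell+1)^2d_0$ and
$\sigma_{n-1}\le(\ell+2)^2d_1$. Substituting these bounds in part 2, we obtain
(\ref{ineq}).
\medskip

\noindent{\tt Remark}. Along the polar curve, the Hessian determinant of the
tangent hyperplane is a section of a line bundle of degree $\kappa$. When a
general plane section of $X^*$ has only nodes and cusps, $\kappa$ is the number
of cusps. So part 2 is a formula of Pl\"ucker type. This interpretation is not
needed below.
\medskip

We say that $X$ is {\it covered} by curves of some kind if a general point of
$X$ lies on such a curve. A divisor class is {\it pseudoeffective} if it is a
limit of effective rational classes.

\begin{Thm}\label{level}
Put $\tau:=\frac12\big(n+3-3(\ell+2)^2\big)$.\\
{\rm 1.} If $\tau\ge0$, then $K+\tau H$ is not pseudoeffective and $X$ is
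uniruled.\\
{\rm 2.} If $\tau>0$, then $X$ is covered by rational curves of degree less
than $(n+1)/\tau$.\\
In particular, if $X$ is not uniruled, then $\ell>\sqrt{n/3+1}-2$.
\end{Thm}

The two smallest values of $\ell$ lead to the following theorem.

\begin{Thm}\label{finite}
{\rm 1.} Let $n$ be even. Then $\kappa\ge12\dim V$, and
$$G\hbox{ is finite}\iff V=0\iff\kappa=0.$$
If these conditions hold, then $K+\frac n2H$ is not pseudoeffective and $X$ is
covered by lines or conics.\\
{\rm 2.} If $n\ge9$ is odd and $G$ is finite, then $K+\frac{n-9}2H$ is not
pseudoeffective.\\
{\rm 3.} If $n\ge29$ is odd and $G$ is finite, then $X$ is covered by lines or
conics.\\
{\rm 4.} If $n\ne5,7$ and $G$ is finite, then $X$ is uniruled.
\end{Thm}

The constants are close to the best possible. For $n$ even, $v_2(\P^n)$ has
$V=0$ and $K+\frac{n+1}2H=0$. For $n$ odd, the image of a smooth quadric under
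$v_2$ has $\ell=0$ and $K+\frac n2H=0$. Neither variety contains a line, so
conics have to be allowed.

\section{Proofs of the theorems}

\subsection{Some generalities}

We use the Lefschetz theorems freely; a reference is \cite[Ch.~1--3]{Vo}. They
give $H^k(X_j)\cong H^k(X)$ for $k<j$, and
$$H^j(X_j)\cong H^j(X)\oplus V_j\qquad(0\le j<n).$$
If $V\ne0$, then $V\otimes\C$ is an irreducible representation of $G$.

We also quote three results. The first is due to Zucker
\cite[\S\S7,\,15]{Zu}. It is also contained in Saito's theory of Hodge modules
\cite{Sa}.
\medskip

\noindent{\bf (Z)} {\it Let $f:M\to\P^1$ be a surjective morphism from a smooth
projective variety. Let $\iota:U\to\P^1$ be the inclusion of a Zariski open set
over which $f$ is smooth, and put $\mathcal R^k=(R^kf_*\Q)|_U$. Then there is
an isomorphism of Hodge structures
$$H^k(M)\cong\bigoplus_{i=0}^2H^i(\P^1,\iota_*\mathcal R^{k-i})\ \oplus\
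\bigoplus_{b\notin U}T_b,$$
where $T_b$ is the kernel of the specialization map from $H^k(f^{-1}(b))$ to
the cohomology of a nearby fibre. Moreover, if $\mathcal W$ is a polarizable
variation of Hodge structure on $U$ with $F^{a+1}\mathcal W=0$, then
$F^{a+2}H^1(\P^1,\iota_*\mathcal W)=0$.}
\medskip

The second is the bend-and-break theorem of Miyaoka and Mori \cite{MM}. We
state it with the constant $n+1$ obtained by Jovanovic, Lehmann and Riedl
\cite{JLR}. The original constant $2n$ suffices for every assertion that does
not bound the degree of the curves.
\medskip

\noindent{\bf (BB)} {\it If $C\subset X$ is an irreducible curve with
$K\cdot C<0$, then every point of $C$ lies on a rational curve of degree at
most $(n+1)\,H\cdot C/(-K\cdot C)$.}
\medskip

The third is due to Ein \cite[\S2]{Ein}.
\medskip

\noindent{\bf (E)} {\it If $X^*$ has codimension $1+\delta$ with $\delta>0$,
then $X$ is covered by lines on which $-K$ has degree $(n+\delta)/2+1$.}

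\subsection{The second moments}

For $0\le j\le n$ put
$$E_j(z):=\sum_{p,q}(-1)^{p+q}h^{p,q}(X_j)\,z^{2p-j},$$
and put $E_{-1}=0$. The first step is to recognise $\Phi_j$ as a second
difference of these polynomials.

\begin{lem}\label{diff}
For $1\le j\le n$ we have $(-1)^j\Phi_j=E_j-(z+z^{-1})E_{j-1}+E_{j-2}$.
\end{lem}
{\it Proof}. Both sides depend only on $X_j$ and its linear sections. We may
therefore assume $j=n$, allowing $n=1$ in this proof. Write
$\langle a\rangle=(z^a-z^{-a})/(z-z^{-1})$ and $P_k=[H^k_\prim(X)]$.

A primitive class of type $(p,q)$ on $X_i$, with $p+q=k$, generates under
multiplication by $H$ a string that contributes
$(-1)^kz^{p-q}\langle i-k+1\rangle$ to $E_i$. By the Lefschetz theorems,
$$E_i=\sum_{k=0}^i(-1)^kP_k\,\langle i-k+1\rangle+(-1)^i[V_i],$$
where the last term is omitted for $i=n$. Now
$$\langle a+1\rangle-(z+z^{-1})\langle a\rangle+\langle a-1\rangle=0
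\quad\hbox{and}\quad\langle0\rangle=0.$$
So in $E_n-(z+z^{-1})E_{n-1}+E_{n-2}$ the terms $P_k$ with $k<n$ cancel. What
is left is $(-1)^n\big(P_n+(z+z^{-1})[V_{n-1}]+[V_{n-2}]\big)$. \qed

We next write $\Phi_n$ and $\Phi_{n-1}$ as the degree $n$ parts of explicit
products. Let $x_1,\dots,x_n$ be the Chern roots of the tangent bundle of $X$.
Put
$$z=e^s,\qquad u=\sinh s,\qquad w=\cosh s,\qquad Q(x)=wx+ux\coth(ux).$$
Then $Q$ is a power series in $x$ with constant term $1$.

\begin{lem}\label{product}
For $k=0$ and $k=1$ we have
$$(-1)^{n-k}\,\Phi_{n-k}(e^s)=\int_X\ \prod_{i=1}^nQ(x_i)\cdot
\Big(\frac{uH}{\sinh uH}\Big)^2\frac{H^k}{Q(H)^{k+2}}\,.$$
\end{lem}
{\it Proof}. By the Hirzebruch--Riemann--Roch theorem \cite{Hi},
$$E_n=z^{-n}\sum_p(-z^2)^p\chi(\Omega_X^p)
=\int_X\prod_ix_i\,\frac{z^{-1}-ze^{-x_i}}{1-e^{-x_i}}
=\int_X\prod_ix_i\Big(w-u\coth\frac{x_i}2\Big).$$
Replacing every $x_i$ by $-2ux_i$ multiplies the integral by $(-2u)^n$, and it
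turns the $i$th factor into $-2u\,Q(x_i)$. Hence $E_n=\int_X\prod_iQ(x_i)$.

The same formula holds for $X_{n-r}$. This variety has class $H^r$ in $X$ and
normal bundle $\cO(1)^{\oplus r}$, so
$$E_{n-r}=\int_X\prod_iQ(x_i)\cdot R^r,\qquad R:=\frac H{Q(H)}\,.$$
For $r=n+1$ both sides vanish, so this is true for $0\le r\le n+1$. By Lemma
\ref{diff},
$$(-1)^{n-k}\Phi_{n-k}=\int_X\prod_iQ(x_i)\cdot R^k\,(1-2wR+R^2).$$
Since $w^2-u^2=1$, we have
$$Q(H)^2(1-2wR+R^2)=\big(Q(H)-wH\big)^2-u^2H^2=\Big(\frac{uH}{\sinh uH}\Big)^2,$$
and the lemma follows. \qed

Expanding at $s=0$ now gives the first two parts of Theorem \ref{formula}.

\begin{lem}\label{moments}
We have $\Phi_n(1)=d_0$, $\Phi_{n-1}(1)=d_1$ and
$$3(\sigma_n+\sigma_{n-1})=2K\cdot\Gamma+nd_0+(n+3)d_1.$$
\end{lem}
{\it Proof}. Let $c=\prod_i(1+x_i)$, and let $\gamma_k$ be the part of degree
$k$ of $\gamma:=c\,(1+H)^{-3}$. From the exact sequence
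$0\to\Omega_X(1)\to J\to\cO_X(1)\to0$ we get
$$c_k(J)=\sum_{i=0}^k\binom{n+1-i}{k-i}c_i(\Omega_X)\,H^{k-i}.$$
For $k=n$ and $k=n-1$ the binomial coefficient is the coefficient of $H^{k-i}$
in $(1-H)^{-2}$ and in $(1-H)^{-3}$, respectively. Therefore
\begin{equation}\label{jets}
d_0=(-1)^n\int_X\frac c{(1+H)^2},\qquad\Gamma=(-1)^{n-1}\gamma_{n-1}.
\end{equation}
At $s=0$ we have $Q(x)=1+x$. So Lemma \ref{product} and (\ref{jets}) give the
first two claims.

Combining the two cases of Lemma \ref{product}, we find
\begin{equation}\label{sum}
(-1)^n(\Phi_n+\Phi_{n-1})(e^s)=\int_X\ \prod_iQ(x_i)\cdot
\Big(\frac{uH}{\sinh uH}\Big)^2\,\frac{Q(H)-H}{Q(H)^3}\,.
\end{equation}
At $s=0$ this says that $\gamma_n=(-1)^n(d_0+d_1)$. Modulo $s^4$ we have
$$Q(x)\equiv1+x+s^2\Big(\frac x2+\frac{x^2}3\Big)
=(1+x)\Big(1+s^2\Big(\frac x3+\frac x{6(1+x)}\Big)\Big),$$
$$\Big(\frac{uH}{\sinh uH}\Big)^2\big(Q(H)-H\big)\equiv
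\Big(1-\frac{s^2H^2}3\Big)\Big(1+s^2\Big(\frac H2+\frac{H^2}3\Big)\Big)
\equiv1+\frac{s^2H}2\,.$$
As $\sum_ix_i=-K$, the coefficient of $s^2$ on the right of (\ref{sum}) is
$$\int_X\gamma\cdot\Big(-\frac K3-\frac H2\Big)
+\frac16\int_X\gamma\cdot\Big(\sum_i\frac{x_i}{1+x_i}-\frac{3H}{1+H}\Big).$$
The second integrand is the result of applying the Euler operator
$\sum_ix_i\,\partial/\partial x_i+H\,\partial/\partial H$ to $\gamma$. Its part
of degree $n$ is therefore $n\gamma_n$. On the left of (\ref{sum}) the
coefficient of $s^2$ is $(-1)^n(\sigma_n+\sigma_{n-1})/2$. Using (\ref{jets})
we conclude that
$$\frac{\sigma_n+\sigma_{n-1}}2=\Big(\frac K3+\frac H2\Big)\cdot\Gamma
+\frac n6(d_0+d_1).$$
Multiplication by $6$ gives the formula. \qed

\subsection{The level along a pencil}

A Hodge structure of level at most $-1$ is understood to be zero. The next
lemma says that passing from a hyperplane section to a pencil raises the level
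by at most one.

\begin{lem}\label{pencil}
Let $\lambda\ge-1$, and suppose that $V_{n-1}$ has level at most $\lambda$.
Then $H^n_\prim(X)$ and $V_{n-2}$ have level at most $\lambda+1$, and
$\deg\Phi_n\le\lambda+1$.
\end{lem}
{\it Proof}. Let $M$ be the blow-up of $X$ along $X_{n-2}$, and let
$f:M\to\P^1$ be the morphism given by the corresponding Lefschetz pencil. We
compute $[H^n(M)]$ in two ways. Put $B=[H^{n-2}(X)]$. The formula for the
cohomology of a blow-up gives
$$[H^n(M)]=[H^n(X)]+[H^{n-2}(X_{n-2})]=[H^n_\prim(X)]+[V_{n-2}]+2B.$$

Now apply (Z) with $k=n$. The variation $\mathcal R^{n-2}$ is constant with
fibre $H^{n-2}(X)$, and $\mathcal R^n$ is its dual up to a Tate twist. So the
terms $i=0$ and $i=2$ contribute $B$ each.

The variation $\mathcal R^{n-1}$ is the direct sum of a constant variation and
a variation $\mathcal W$ with fibre $V_{n-1}$. The constant summand has no
$H^1$ on $\P^1$.

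Finally, every singular fibre has a single node, whose Milnor fibre is homotopy
equivalent to $S^{n-1}$. The space $T_b$ is a quotient of the $(n-1)$st
cohomology of this Milnor fibre. Hence $\dim T_b\le1$, and $[T_b]$ is a
constant.

Comparing the two computations, we get
$$[H^n_\prim(X)]+[V_{n-2}]=[H^1(\P^1,\iota_*\mathcal W)]+\hbox{constant}.$$
If $\mathcal W=0$, the right side is constant and $0\le\lambda+1$. Otherwise
let $a$ be the largest $p$ with $V_{n-1}^{p,q}\ne0$, so that
$2a-(n-1)\le\lambda$. By (Z), every type $(p,q)$ occurring in
$H^1(\P^1,\iota_*\mathcal W)$ has $p\le a+1$. Since $p+q=n$, this gives
$$p-q\le2(a+1)-n\le\lambda+1.$$
Both terms on the left have non-negative coefficients, so each has degree at
most $\lambda+1$. The bound for $\Phi_n$ follows from (\ref{defPhi}). \qed

Two applications of this lemma yield part 3 of Theorem \ref{formula}.

\begin{lem}\label{degrees}
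We have $\deg\Phi_n\le\ell+1$ and $\deg\Phi_{n-1}\le\ell+2$.
\end{lem}
{\it Proof}. Lemma \ref{pencil} with $\lambda=\ell$ gives the first bound, and
shows that $V_{n-2}$ has level at most $\ell+1$. If $n\ge3$, we apply the lemma
again, to $X_{n-1}$ and with $\lambda=\ell+1$. If $n=2$, then
$\deg\Phi_1\le1\le\ell+2$. \qed

\subsection{The polar curve}

\begin{lem}\label{moving}
Suppose that $d_0>0$.\\
{\rm 1.} Every pseudoeffective class $D$ satisfies $D\cdot\Gamma\ge0$.\\
{\rm 2.} If $K\cdot\Gamma<0$, then $d_1>0$ and $X$ is covered by rational
curves of degree at most $(n+1)d_1/(-K\cdot\Gamma)$.
\end{lem}
{\it Proof}. Let $W=H^0(\P^N,\cO(1))$. The evaluation map $W\otimes\cO_X\to J$
is surjective. Its kernel $\mathcal N$ has rank $N-n$, and this is positive
because $J$ is not trivial. The bundle of lines in $\mathcal N$ is the conormal
variety
$$\Lambda=\{(x,h):h\hbox{ is tangent to }X\hbox{ at }x\}\subset X\times\P(W).$$
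It is irreducible of dimension $N-1$. Let $\pi:\Lambda\to X$ and
$\rho:\Lambda\to\P(W)$ be the projections, and let $\zeta$ be the pull-back of
the hyperplane class by $\rho$. Since $c(\mathcal N)\,c(J)=1$, we have
$$\pi_*(\zeta^{N-1})=d_0,\qquad\pi_*(\zeta^{N-2})=\Gamma.$$
As $d_0>0$, the map $\rho$ is generically finite onto its image. By Bertini's
theorem, the preimage of a general plane in $\P(W)$ is an irreducible curve
$\widetilde C$ of class $\zeta^{N-2}$. Thus $\pi_*[\widetilde C]=\Gamma$. These
curves sweep out a dense subset of $\Lambda$.

Given an effective divisor $D$ on $X$, we can choose $\widetilde C$ not
contained in $\pi^{-1}(D)$. So $D\cdot\Gamma\ge0$, and part 1 follows by taking
limits.

If $K\cdot\Gamma<0$, then $\Gamma\ne0$. So $C=\pi(\widetilde C)$ is an
irreducible curve, and $\Gamma$ is a positive multiple of its class. In
particular $d_1>0$. Such a curve $C$ passes through a general point of $X$, and
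(BB) gives part 2. \qed

\noindent{\it Proof of Theorem} \ref{level}. Suppose first that $d_0=0$. By
(\ref{defPhi}) we have $2\dim V\le\Phi_n(1)=d_0$. Hence $\ell=-1$ and
$\tau=n/2$. The dual variety is not a hypersurface. By (E), or trivially if $X$
is a linear space, $X$ is covered by lines on which $K+\tau H$ is negative. A
pseudoeffective class cannot be negative on a covering family of curves, so
both parts hold.

Now suppose that $d_0>0$. Inequality (\ref{ineq}) can be written as
\begin{equation}\label{ineq2}
2(K+\tau H)\cdot\Gamma\le-\big(n-3(\ell+1)^2\big)\,d_0 .
\end{equation}
The factor $n-3(\ell+1)^2$ equals $n$ if $\ell=-1$. If $\ell\ge0$, it equals
$2\tau+6(\ell+1)$, which is positive when $\tau\ge0$. So for $\tau\ge0$ we
obtain
$$(K+\tau H)\cdot\Gamma<0.$$
By part 1 of Lemma \ref{moving}, $K+\tau H$ is not pseudoeffective. Moreover
$-K\cdot\Gamma>\tau d_1\ge0$. By part 2 of that lemma, $X$ is covered by
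rational curves, and for $\tau>0$ their degree can be taken less than
$(n+1)/\tau$.

The last assertion of the theorem is a restatement of the inequality
$\tau<0$. \qed

\subsection{Finite monodromy}

The following fact is well known, see \cite{De73}. We include the short
argument.

\begin{lem}\label{finlevel}
The group $G$ is finite if and only if $\ell\le0$.
\end{lem}
{\it Proof}. We may assume $V\ne0$. If $\ell=0$, then $G$ preserves a lattice
and, by the Hodge--Riemann relations, a definite quadratic form. So $G$ is
finite.

Conversely, let $G$ be finite. The local system with fibre $V$ becomes trivial
on a finite \'etale cover of the space of smooth hyperplane sections. By the
theorem of the fixed part \cite[\S4.1]{De71}, the Hodge components of a flat
section on this cover are flat. Hence the subbundles with fibres $V^{p,q}$ are
flat, and each $V^{p,q}$ is stable under $G$. By irreducibility only one type
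$(p,q)$ occurs, and by Hodge symmetry it has $p=q$. \qed

\noindent{\it Proof of Theorem} \ref{finite}. Part 1. The weight of $V$ is odd,
so $\ell\ne0$. By Lemma \ref{finlevel}, $G$ is finite if and only if $V=0$. By
Theorem \ref{formula},
$$\kappa=3\sigma_n+3(\sigma_{n-1}-d_1).$$
All exponents of $\Phi_{n-1}$ are odd, so $\sigma_{n-1}\ge\Phi_{n-1}(1)=d_1$.
A term $z^k$ of $[V]$ has $k$ odd, and it contributes
$(k+1)^2+(k-1)^2\ge4$ to $\sigma_n$. Thus $\kappa\ge12\dim V$, and $\kappa=0$
implies $V=0$.

Conversely, let $V=0$. Then $\deg\Phi_n\le0$ and $\deg\Phi_{n-1}\le1$. So
$\sigma_n=0$ and $\sigma_{n-1}=d_1$, which gives $\kappa=0$. In this case
Theorem \ref{level} applies with $\tau=n/2$. The rational curves it provides
have degree less than $2+2/n\le3$, so they are lines or conics.

Parts 2 and 3. Here $\ell\le0$, so $\tau\ge(n-9)/2\ge0$. By Theorem
\ref{level}, the class $K+\tau H$ is not pseudoeffective, and hence neither is
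$K+\frac{n-9}2H$. If $n\ge29$, then $(n+1)/\tau\le2(n+1)/(n-9)\le3$.

Part 4. For $n$ even, and for odd $n\ge9$, we have just seen that $\tau\ge0$,
so $X$ is uniruled by Theorem \ref{level}. The case $n=3$ is known: finiteness
of $G$ is then equivalent to $H^0(K+H)=0$, and every threefold on Sommese's
list of those with $H^0(K+H)=0$ is uniruled. See \cite{So} and \cite{Lv22}.
\qed

\section{Large monodromy and Hodge classes}

\subsection{Hyperplane sections}

\begin{cor}\label{big}
Let $X$ be a smooth projective variety of dimension $n\ge2$, $n\ne5,7$, that is
not uniruled. Then, for every embedding of $X$ in a projective space, $V$ is
non-zero and $G$ is Zariski dense in $Sp(V)$ for $n$ even and in $O(V)$ for $n$
odd.
\end{cor}
{\it Proof}. By part 4 of Theorem \ref{finite} the group $G$ is infinite, and
so $V\ne0$. Now apply Deligne's alternative \cite[\S4.4]{De80}. \qed

The next corollary is a Noether--Lefschetz theorem in which the hyperplane
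class need not be replaced by a multiple. Its hypothesis holds in particular if
$X$ is not uniruled and $n\ge9$.

\begin{cor}\label{NL}
Let $n=2m+1\ge9$. Suppose that $X$ is not uniruled, or that $K+\frac{n-9}2H$ is
pseudoeffective, or that $n\ge29$ and $X$ is not covered by lines or conics.
Then, for a very general hyperplane section $Y$, every rational Hodge class in
$H^{2m}(Y)$ is the restriction of a Hodge class on $X$.
\end{cor}
{\it Proof}. By Theorem \ref{finite} and Lemma \ref{finlevel} we have $\ell>0$.
For $Y$ very general, the Hodge classes in $V$ form a subspace stable under $G$
(see \cite[\S3.3]{Vo}). This subspace is proper because $\ell>0$, so it is zero
by irreducibility. Since $H^{2m}(Y)=H^{2m}(X)\oplus V$ as Hodge structures, the
result follows. \qed

\subsection{Zero loci of vector bundles}

Let $\mathcal E$ be a vector bundle of rank $e$ on a smooth projective variety
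$S$. It is called very ample if $\cO(1)$ is very ample on the bundle
$\P(\mathcal E)$ of its one-dimensional quotients. A sum of very ample line
bundles is an example, so complete intersections are included below. For
$\mathcal E$ very ample and $Z$ the zero locus of a general section, of
dimension $r=\dim S-e\ge1$, the map $H^r(S)\to H^r(Z)$ is injective
\cite[\S7.1]{La}. We denote its cokernel by $V_Z$.

\begin{cor}\label{bundle}
Suppose that $\mathcal E$ is very ample and that $K_S+\det\mathcal E$ is
pseudoeffective. Then the level $\ell$ of $V_Z$ satisfies $3(\ell+2)^2>r+2$. In
particular $V_Z\ne0$. If $r\ge10$ is even and the section is very general, then
every rational Hodge class in $H^r(Z)$ comes from $S$.
\end{cor}
{\it Proof}. We use the Cayley trick. Let $X=\P(\mathcal E)$, embedded by
$\cO(1)$. Its dimension is $n=r+2e-1$. A section of $\mathcal E$ defines a
hyperplane section $Y$ of $X$. This is a $\P^{e-2}$-bundle over $S\setminus Z$
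(empty if $e=1$) and a $\P^{e-1}$-bundle over $Z$. By additivity and purity,
the following equalities hold in the Grothendieck group of Hodge structures:
$$H^{n-1}(Y)=\sum_{i=0}^{e-2}H^{n-1-2i}(S)(-i)+H^r(Z)(1-e),$$
$$H^{n-1}(X)=\sum_{i=0}^{e-1}H^{n-1-2i}(S)(-i).$$
Polarizable Hodge structures are semisimple, so subtracting gives
$V\cong V_Z(1-e)$. Thus $V$ has level $\ell$.

The class $K+eH$ is the pull-back of $K_S+\det\mathcal E$, so it is
pseudoeffective. By Theorem \ref{level} this forces $\tau<e$, that is,
$$3(\ell+2)^2>n+3-2e=r+2.$$
This excludes $\ell=-1$, and for $r\ge10$ it also excludes $\ell=0$. In the
latter case $V$ has no non-zero Hodge classes for a very general section, as in
the proof of Corollary \ref{NL}. The same is then true of $V_Z$. \qed

\section{Conclusion}

In every even dimension, a variety without vanishing cycles is covered by lines
or conics, as it is for surfaces by Zak's theorem. In odd dimension $n\ge9$,
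finite monodromy again forces rational curves. These results do not amount to a
classification. Already the varieties with $V=0$ include all those whose dual
variety is not a hypersurface.

The dimensions $5$ and $7$ escape for the following reason. Let $n$ be odd and
$\ell=0$, and let $a_0$ be the constant term of $\Phi_{n-1}$. Then
$\sigma_n=d_0$ and $\sigma_{n-1}=4(d_1-a_0)$, so Theorem \ref{formula} becomes
$$2K\cdot\Gamma+(n-3)\,d_0+12a_0=(9-n)\,d_1 .$$
We have used only that $a_0\ge0$. For $n=5$ and $n=7$ this shows that $K-2H$
and $K-H$, respectively, are not pseudoeffective, and no more. An estimate
$a_0\ge d_1/3$ would settle both cases. It holds in the examples of Section 2
with $\ell=0$, but we have no proof of it in general.

It also remains open whether the lower bound of order $\sqrt n$ for the level
of a non-uniruled variety can be replaced by one that is linear in $n$.

\end{document}
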